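\documentclass[leqno,11pt,a4paper]{amsart}
\usepackage{amssymb,enumitem}
\usepackage[margin=2.7cm]{geometry}
\setlist[enumerate]{label=\normalfont(\roman*)}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{eg}[thm]{Example}
\DeclareMathOperator{\Tri}{Tri}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Pic}{Pic}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\tV}{\widetilde{V}}

\begin{document}
\title{A classification of del Pezzo surfaces with quotient singularities}
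\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We list, without repetition, the $\QQ$-Gorenstein deformation families of del Pezzo surfaces with quotient singularities whose general member has an anti-canonical divisor or is K-unstable. No condition is placed on the basket, the index or the Picard rank. The list contains every family of degree greater than $9/5$ and, for each $\varepsilon>0$, all but finitely many families of degree at least $\varepsilon$. Its singular families are indexed by triangulated polygons and by $\CC^*$-surfaces with three multiple fibres. Exactly those of the first kind admit toric degenerations, so we also obtain a list of all mutation classes of Fano polygons.
\end{abstract}
\maketitle

\section{Introduction}

Smooth del Pezzo surfaces form ten deformation families. With quotient singularities there are infinitely many, and these have been classified by first fixing an invariant. Alexeev--Nikulin \cite{AN} and Fujita--Yasutake \cite{FY} treat Gorenstein index two and three, and Keel--McKernan \cite{KM} and Lacini \cite{La} treat Picard rank one. Following Reid--Suzuki \cite{RS}, one may instead fix the singularities. Corti--Heuberger \cite{CH} find $29$ families with $\frac13(1,1)$ points, and Cavey--Prince \cite{CP} find $k+6$ families with a single $\frac1k(1,1)$ point.

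In this article we treat all baskets at once, using two kinds of combinatorial data. The first is an \emph{admissible word} $w$, which is a cyclic sequence of integers (Definition~\ref{dfn:admissible}), together with an element of a finite set $\Tri(w)$ of triangulations of a polygon (Definition~\ref{dfn:tri}). The second is a \emph{Platonic datum}, which consists of three concave functions on an interval and an integer (Definition~\ref{dfn:platonic}).

\begin{thm}\label{thm:main}
The $\QQ$-Gorenstein deformation families of complex del Pezzo surfaces with quotient singularities whose general member has $h^0(-K)>0$, or is not K-semistable, are:
\begin{enumerate}
\item the ten families of smooth surfaces;
\item one family for each isomorphism class of pairs $(w,T)$, where $w$ is an admissible word and $T\in\Tri(w)$;
\item one family for each isomorphism class of Platonic data.
\end{enumerate}
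No family appears twice.
\end{thm}

\begin{cor}\label{cor:degree}
Every family of del Pezzo surfaces with quotient singularities and $K^2>9/5$ appears in Theorem~\ref{thm:main}. For each $\varepsilon>0$, all but finitely many families with $K^2\geq\varepsilon$ appear.
\end{cor}

We do not classify the remaining families, which are generically K-semistable and have no anti-canonical divisor. The series of Johnson--Koll\'ar \cite{JK}, whose degrees tend to zero, is among them. The singular families in our list have the following properties, in notation introduced below.
\[
\begin{array}{c||c|c|c}
 & K^2 & \text{general anti-canonical divisor} & \text{toric degeneration}\\ \hline
\text{(ii)} & \sum\delta_i & \text{a cycle of rational curves} & \text{yes}\\
\text{(iii)} & 2\int g & \text{absent, or not log canonical} & \text{no}
\end{array}
\]

Mirror Symmetry suggests classifying del Pezzo surfaces through mutations of Fano polygons \cite{A+,KNP}. The next result says which families this reaches, and determines the mutation classes.

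\begin{thm}\label{thm:toric}
A family contains a toric surface if and only if it is of type \textup{(i)} or \textup{(ii)}. These families are in bijection with the mutation classes of Fano polygons.
\end{thm}

The bijection between mutation classes and families containing a toric surface is \cite[Conjecture~A]{A+}. It was proved for smooth surfaces in \cite{KNP}, and Corti \cite{Co} sketches a general proof due to Hacking. That argument does not enumerate the classes or decide when a toric degeneration exists. Here the conjecture follows from Theorem~\ref{thm:main} by counting.

Families of type (ii) are reduced to Looijenga pairs. The division of these pairs by monodromy, and their uniqueness when the monodromy is of Kodaira type, are due to Mandel \cite{Ma}; see \cite{GL,LMM} for related symplectic results. We use triangulations as Conway--Coxeter \cite{CC} and Stevens \cite{St} do. For type (iii) we use the special divisors of K-stability. The key point is Proposition~\ref{pro:unique}: a surface with no log canonical anti-canonical divisor has so few special divisors that its degeneration to a $\CC^*$-surface is canonical.

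\section{Preliminaries on Surfaces}

\subsection{Deformations}

We work over $\CC$. A \emph{del Pezzo surface} is a normal projective surface $X$ with quotient singularities and $-K_X$ ample. We write $A(E)$ for the log discrepancy of a divisor $E$ over $X$, and $H$ for the pull-back of $-K_X$ to any surface over $X$. A \emph{complement} is a divisor $D\in|-K_X|$ such that $(X,D)$ is log canonical (lc).

All deformations are $\QQ$-Gorenstein, that is, locally induced by equivariant deformations of the index one cover. This cover is a hypersurface, and there are no local-to-global obstructions \cite[Proposition~3.1]{HP}. So the moduli stack is smooth, and its tangent space fits into
\begin{equation}\label{eq:T1}
0\to H^1(X,T_X)\to T^1_X\to\textstyle\bigoplus_x T^1_{X,x}\to0 .
\end{equation}
A \emph{family} is a connected component of this stack. It is irreducible, and its general member has only \emph{rigid} singularities, meaning $T^1_{X,x}=0$. A rigid singular point is never Gorenstein.

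The sheaves $\cO(-mK_X)$, $m\geq0$, commute with base change and have no higher cohomology. Hence the pairs $(X,D)$ with $D\in|-K_X|$ form a projective bundle over each family. If one member has a complement then the general pair is lc, and we say that \emph{the family has a complement}.

We recall the cyclic case from \cite{AK,A+}. Consider a cone in $\ZZ^2$ with primitive generators $p,p'$ and $\det(p,p')>0$. Write $p-p'=\omega\rho$ with $\rho$ primitive and $\omega>0$. The \emph{width} is $\omega$ and the \emph{height} is $h=\det(\rho,p)$. Define $e$ modulo $h$ by $ep-\rho\in h\ZZ^2$. The toric germ is
\[
(xy=z^\omega)\subset\tfrac1h(1,\omega e-1,e),
\]
with boundary $z=0$, and the deformations of this pair are
\begin{equation}\label{eq:local}
xy=z^\omega+\textstyle\sum_{1\leq j\leq\omega/h}t_jz^{\omega-jh}.
\end{equation}
A general deformation replaces $\omega$ by its residue modulo $h$, and preserves $h$, $e$ and the order of the two branches. If the residue is zero, both surface and boundary become smooth. The germ is singular and rigid exactly when $\omega<h$. We then call it \emph{residual}.

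\begin{lem}\label{lem:reduced}
Suppose that $D\in|-K_X|$ is reduced and that the singular points of $X$ on $D$ are cyclic. Then the family of $X$ has a complement.
\end{lem}
\begin{proof}
Regard $X$ as a smooth orbifold. The local-to-global obstructions to deforming $(X,D)$ lie in $H^2(T(-\log D))$. This is dual to $H^0(\Omega^1(\log D)(-D))\subset H^0(\Omega^1)=0$. At each singular point of $D$ take an orbifold chart with eigen-coordinates $x,y$. The equation $\phi$ of $D$ has the same character as $xy$, so we may deform it to $\phi+txy$. This is lc for general $t$.
\end{proof}

\subsection{Surfaces with a $\CC^*$-action}\label{sec:cstar}

We use the standard description of $\CC^*$-surfaces \cite{OW,PS,IS}. Let $\CC^*$ act effectively on a del Pezzo surface $X$, with rational quotient $\PP^1$, and fix a rational function $\phi$ of weight one. The closure of a one-dimensional orbit lies over some $y\in\PP^1$. Its \emph{type} is the coprime pair $(l,q)$, where $l$ is its multiplicity in the fibre and $q$ is the order of $\phi$ along it. Put
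\begin{equation}\label{eq:f}
f_y(u)=\min\frac{1+qu}{l},\qquad g(u)=2+\sum_y\big(f_y(u)-1\big),
\end{equation}
where the minimum is over the curves above $y$. There is an interval $[-a,b]$, with $a,b>0$, such that the weight $k$ part of $H^0(X,-mK_X)$ is
\begin{equation}\label{eq:sections}
H^0\Big(\PP^1,\,-mK_{\PP^1}+\sum_y\lfloor mf_y(k/m)-m\rfloor\,y\Big)
\end{equation}
for $k/m\in[-a,b]$, and is zero otherwise.

The function $g$ is positive on $(-a,b)$. At each end either $g=0$, and the end corresponds to an isolated fixed point, or $g>0$, the end is $\pm1$, and it corresponds to a curve of fixed points. The curves above $y$ correspond to the linear pieces of $f_y$ on $[-a,b]$. Conversely, any collection of functions of this form, almost all equal to $1$, on such an interval defines a del Pezzo surface. Changing $\phi$ adds $m_yu$ to $f_y$, where $m_y\in\ZZ$ and $\sum m_y=0$.

The \emph{level} of a fixed point is the weight of $-K_X$ there. The \emph{source} and the \emph{sink} have levels $-a$ and $b$. The other fixed points correspond to the breaks of the $f_y$, and a break at $u$ has level $u$. Such a point is toric, with cone spanned by the two adjacent types.

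An isolated source is a cyclic quotient exactly when at most two of the curves through it have $l>1$. If it is smooth, these multiplicities are coprime. It is Gorenstein if $a$ and all $f_y(-a)$ are integers, by \eqref{eq:sections}. The same holds for the sink.

We have $f_y(0)=1/l_y$, where $l_y$ is the largest multiplicity above $y$. Call $y$ \emph{multiple} if $l_y>1$. Since $g(0)>0$ there are at most three multiple fibres, and if there are three then some $l_y$ equals $2$. By \eqref{eq:sections}, $-K_X$ has a non-zero section of weight zero if and only if there are at most two.

\begin{lem}\label{lem:two}
If $X$ has at most two multiple fibres then its family contains a toric surface. In particular the family has a complement.
\end{lem}
\begin{proof}
Place the multiple fibres in $\{0,\infty\}$. For any other $y$ the function $f_y-1$ has integer slopes and can break only at $0$. So $mf_y(k/m)\in\ZZ$, and the spaces \eqref{eq:sections} keep their dimension as all such $y$ move to $0$. The limit is described by $f_\infty$ and $f_0+\sum_{y\neq0,\infty}(f_y-1)$, which again has the form \eqref{eq:f}. It is an anti-canonically polarised del Pezzo surface with at most two non-trivial fibres, and hence is toric.
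\end{proof}

\begin{lem}\label{lem:weights}
If $x$ is a fixed point of level $u$, the weights on $T^1_{X,x}$ are positive multiples of $u$.
\end{lem}
\begin{proof}
Write the germ as $\CC^2/G$ with a linear action of a finite cover of $\CC^*$. If $G$ is abelian the action is toric. The section $(dx\wedge dz/x)^{-1}$ generates $-K$ on the index one cover, so $z$ has weight $-u$. Then $\partial/\partial t_j$ in \eqref{eq:local} has weight $jhu$. If $G$ is not abelian the action is by scalars. The claim then holds because the Tjurina algebra of a du Val singularity lies in degrees below that of its equation.
\end{proof}

\subsection{Special divisors}

Adapting a term from \cite{KM}, a \emph{tiger} is an effective $\QQ$-divisor $\Delta\sim_\QQ-\lambda K_X$, with $\lambda<1$, such that $(X,\Delta)$ is lc but not klt. A divisor $E$ over $X$ is \emph{special} if it is the only lc place of some tiger. We use three known facts.

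\begin{enumerate}[label=(S\arabic*)]
\item Every tiger has a special lc place. This is tie-breaking \cite[\S8.7]{Ko}.
\item For special $E$, the filtration of the anti-canonical ring by $\ord_E$ gives a $\CC^*$-equivariant degeneration of $X$ over $\mathbb{A}^1$ to a del Pezzo surface $X_E$. Up to base change, every equivariant degeneration to a del Pezzo surface with non-trivial action arises so \cite[Theorem~4.12]{Xu}. A section $s$ of $-mK_X$ specialises to one of weight $\ord_E(s)-mA(E)$, and the tangent space of $\mathbb{A}^1$ has weight $1$.
\item Choose a basis of $H^0(-mK_X)$ compatible with $\ord_E$, average its divisors, and divide by $m$. The order along $E$ of the result tends to a limit $S(E)$. Then $X$ fails to be K-semistable if and only if $S(E)>A(E)$ for some special $E$ \cite{LX,Fu}.
\end{enumerate}
By \eqref{eq:sections}, $S(E)-A(E)$ has the sign of $\int_{-a}^b u\,g(u)\,du$ computed on $X_E$.

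\section{Classifying Looijenga Pairs}\label{sec:looijenga}

A \emph{word} $w=(w_1,\dots,w_n)$, $n\geq2$, is a cycle graph with integer weights on its vertices. Isomorphisms of words may reverse the orientation. A \emph{Looijenga pair of type $w$} is a smooth projective rational surface $Y$ with a cycle of smooth rational curves $D\in|-K_Y|$, whose dual graph, weighted by self-intersection, is identified with $w$. Let $\cL(w)$ be the set of deformation classes of such pairs.

Blowing up a node of $D$ replaces $(\dots,s,t,\dots)$ by $(\dots,s-1,-1,t-1,\dots)$, and induces a bijection on $\cL$. We call this a \emph{corner} blow-up, and the blow-up of a smooth point of $D$ an \emph{interior} blow-up. A word is \emph{positive} if its intersection form is not negative semi-definite.

\subsection{Monodromy}

Let $\tV$ be the universal cover of $\RR^2\setminus\{0\}$ and let $\iota$ be rotation of $\tV$ through $\pi$. A word determines lattice points $v_i\in\tV$, $i\in\ZZ$, by
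\[
\det(v_i,v_{i+1})=1,\qquad v_{i-1}+v_{i+1}=-w_iv_i,
\]
with each $v_{i+1}$ less than $\pi$ anticlockwise from $v_i$. The \emph{monodromy} $\mu$ is the lift of an element of $\mathrm{SL}_2(\ZZ)$ with $\mu v_i=v_{i+n}$. Put $\theta(v)=\arg\mu v-\arg v$, and let $[\theta^-,\theta^+]$ be its range. This interval has length less than $\pi$. Comparisons of $\theta$ with multiples of $\pi$ do not depend on the basis.

If $w$ is positive then $\theta^->0$. For otherwise $\mu$ fixes a ray, and the $v_i$ lie in a half-plane $\{\ell>0\}$ with $\ell\circ\mu$ proportional to $\ell$. With $x_i=\ell(v_i)$, the intersection form is then
\[
-\sum_{i\bmod n}x_ix_{i+1}\,(y_i/x_i-y_{i+1}/x_{i+1})^2\leq0 .
\]
So a positive word gives a complete $\mu$-invariant unimodular fan in $\tV$. Any two such fans have a common refinement obtained by corner blow-ups. We may therefore compute $\cL(w)$ using any of them. Put $\tau=\iota^{-1}\mu$.

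\begin{dfn}\label{dfn:tri}
For a positive word $w$ define $\Tri(w)$ as follows.
\begin{enumerate}[label=(\alph*)]
\item If $\theta^+>2\pi$ then $\Tri(w)$ is empty.
\item Suppose $\theta^-\leq\pi<\theta^+$. Then $\tau$ is hyperbolic or unipotent, and $\{\theta>\pi\}$ is a union of open convex sectors, permuted transitively by $\iota$. Take the convex hull of the lattice points in one sector. The lattice points $u_j$ on its boundary satisfy
\[
u_{j-1}+u_{j+1}=d_ju_j,\qquad d_j\geq2,\qquad\tau u_j=u_{j+r}
\]
for some $r\geq1$. If $r\geq3$, then $\Tri(w)$ is the set of triangulations of the polygon with vertices $j\in\ZZ/r$ in which the number $k_j$ of triangles at $j$ is at most $d_j$, for every $j$.
\item In all other cases, including (b) with $r\leq2$, $\Tri(w)$ is a single point.
\end{enumerate}
\end{dfn}

The polygon in (b) is canonically attached to $w$, so $\Aut(w)$ acts on $\Tri(w)$.

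\begin{lem}\label{lem:normal}
Let $\mu$ be any lift of an element of $\mathrm{SL}_2(\ZZ)$ with $\theta^->0$. It has an invariant complete unimodular fan with word
\[
\begin{cases}
(-1,-1),\ (-1,-2)\text{ or }(-1,-3), & \text{if }\theta^+<\pi;\\
(0,-k)\text{ with }k\geq0, & \text{if }\theta^+=\pi;\\
(0,0,-d_1,\dots,-d_r)\text{ with }r\geq2, & \text{if }\theta^+>\pi.
\end{cases}
\]
In the last case the $d_j$ may be read from any $\tau$-invariant unimodular fan $(u_j)$ on a component of $\{\theta>\pi\}$ with $r\geq2$ rays per period.
\end{lem}
\begin{proof}
If $\theta^+<\pi$ then $\mu$ has trace $t\in\{0,\pm1\}$. The positive definite form $\det(v,\mu v)$ has discriminant $-3$ or $-4$, so it takes the value $1$. Use the translates of such a $v$ and of $v+\mu v$. The word is $(-1,-2-t)$.

If $\theta^+=\pi$ there is an oriented basis $v,v'$ with $\tau v=v$ and $\tau v'=v'+kv$, $k\geq0$. Use the translates of $v$ and $v'$.

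If $\theta^+>\pi$, let $\Sigma_j$ be the fan generated by the $\mu$-translates of $u_j,\dots,u_{j+r+1}$. The next ray is $\mu u_j=\iota u_{j+r}$, and the previous one is $\iota^{-1}u_{j+1}$. So $u_j$ and $u_{j+r+1}$ have weight $0$, and each intermediate $u_i$ has weight $-d_i$.
\end{proof}

\subsection{Triangulations}

We regard a $2$-gon as having one triangulation, with $k_1=k_2=0$.

\begin{lem}\label{lem:ruled}
For any integers $d_1,\dots,d_r$, $r\geq2$, the set $\cL(0,0,-d_1,\dots,-d_r)$ is in bijection with the triangulations of an $r$-gon satisfying $k_j\leq d_j$ for all $j$.
\end{lem}
\begin{proof}
Write $D=F+S+B_1+\dots+B_r$ in cyclic order. The pencils $|F|$ and $|S|$ define a morphism $Y\to\PP^1\times\PP^1$, which is birational as $F\cdot S=1$. It maps $D$ onto the square formed by the images of $F,S,B_1,B_r$. Since $D$ is anti-canonical, the morphism is a composite of corner and interior blow-ups. No centre lies on $F$ or $S$, as $F^2=S^2=0$.

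Whenever $B_j$ is created by blowing up $B_i\cap B_k$, draw the triangle $(i,j,k)$. These triangles form a triangulation, and each triangulation comes from exactly one toric blow-up of the corner $B_1\cap B_r$. On that toric surface $B_j^2=-k_j$. The remaining $d_j-k_j\geq0$ blow-ups on $B_j$ are interior, and their centres vary in an irreducible parameter space.

It remains to see that the triangulation is a deformation invariant. The lattice $\langle F,S\rangle^\perp\subset\Pic Y$ is diagonal, with the total transforms of the exceptional curves as a basis. These are its only classes $\epsilon$ with $\epsilon^2=K_Y\cdot\epsilon=-1$. Such a class has non-zero intersection with one component of $D$ for an interior blow-up, and with the three vertices of its triangle for a corner blow-up.
\end{proof}

\begin{pro}\label{pro:looijenga}
For a positive word $w$ there is an $\Aut(w)$-equivariant bijection $\cL(w)\cong\Tri(w)$. The pairs in each class are the fibres of one family over an irreducible base.
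\end{pro}
\begin{proof}
Apply Lemma~\ref{lem:normal}.

\emph{Case $\theta^+<\pi$.} Contract a $(-1)$-component. The boundary becomes an irreducible nodal curve with $D^2\in\{1,2,3\}$, so $-K$ is nef and big. Hence the surface is obtained from a nodal plane cubic by $9-D^2$ interior blow-ups. A nodal cubic with ordered branches is unique up to projectivity, so there is one class.

\emph{Case $\theta^+=\pi$.} Here $D=F+B$, where $F$ is a fibre of a ruling and $B$ is a bisection, and $K^2=4-k$. Contracting curves in fibres gives $\FF_e$, with $B$ still smooth. As $B$ meets the negative section in $1-e$ points, $e\leq1$. Since $K^2<8$ we can arrange $e=1$. So the pair comes from a line and a transverse conic in $\PP^2$, by one interior blow-up on the line and $k+4$ on the conic. This configuration, with its nodes ordered, is unique up to projectivity. Again there is one class.

\emph{Case $\theta^->\pi$.} Lemma~\ref{lem:normal} also applies to $\tau$, and provides the fan $(u_j)$. If $\theta^+\leq2\pi$ then $r=2$ and $d_1,d_2\geq0$, so Lemma~\ref{lem:ruled} gives one class. If $\theta^+>2\pi$ then $r\geq4$ and some $d_j=0$, so it gives none.

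\emph{Case $\theta^-\leq\pi<\theta^+$.} Use the fan $(u_j)$ of Definition~\ref{dfn:tri}, subdivided once if $r=1$. Lemma~\ref{lem:ruled}, applied to any $\Sigma_j$, gives the bijection. Automorphisms of $w$ permute the fans $\Sigma_j$, and the rule in Lemma~\ref{lem:ruled} is unchanged by reversing the cycle. So it suffices to show, for $r\geq3$, that $\Sigma_0$ and $\Sigma_1$ give the same triangulation.

These fans differ only in the translates of the half-plane between $u_{r+1}$ and $\iota u_{r+1}$. There each has one ray, which corresponds to a curve of square zero. The two surfaces are isomorphic away from these curves, so the curves are fibres of the same ruling. Another fibre contains the curves of $u_2,\dots,u_r$. On either surface, contracting the other components of that fibre leaves self-intersections $-k_2,\dots,-k_r$. So these numbers agree, and then $k_1$ agrees because $\sum k_j=3r-6$. The $k_j$ determine a triangulation, by repeatedly removing a vertex with $k_j=1$.
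\end{proof}

\section{Families with a Complement}

Let $\Gamma=(-b_1,\dots,-b_s)$ be the chain resolving $\frac1N(1,q)$, so that $N/q=[b_1,\dots,b_s]$. It is residual when $\gcd(N,q+1)^2<N$. Its first and last curves have log discrepancies
\[
\alpha=(1+q)/N,\qquad\beta=(1+q')/N,
\]
where $qq'\equiv1\bmod N$ and $0<q'<N$.

\begin{dfn}\label{dfn:admissible}
A word $w=(\Gamma_1,c_1,\dots,\Gamma_m,c_m)$, $m\geq1$, is \emph{admissible} if each $\Gamma_i$ is a residual chain and each $c_i$ is an integer with
\[
\delta_i:=c_i+\beta_i+\alpha_{i+1}>0 .
\]
\end{dfn}

As $\alpha_i,\beta_i<1$ we have $c_i\geq-1$, so $w$ determines this decomposition. Let $(Y,D)$ have type $w$, and let $C_i$ be the component with weight $c_i$. Contracting the chains gives a surface $X$ with $H=\sum C_i+\sum A(E)E$, the second sum running over the contracted curves. By adjunction $H\cdot C_i=\delta_i$. So $H^2=\sum\delta_i$, and the same calculation shows that every admissible word is positive.

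\begin{pro}\label{pro:nodal}
The families which have a complement and a singular general member are in bijection with the isomorphism classes of pairs $(w,T)$, with $w$ admissible and $T\in\Tri(w)$.
\end{pro}
\begin{proof}
Let $(X,D_X)$ be a general pair in such a family. On the minimal resolution $Y$, the crepant pull-back $D$ of $D_X$ is a nodal anti-canonical curve. No singular point of $X$ is du Val, so $D$ contains every exceptional curve. Hence $D$ is a cycle of smooth rational curves, and the singularities are cyclic and residual. A non-exceptional component $C$ has $D\cdot C\geq H\cdot C>0$.

Suppose that two non-exceptional components meet at $p$. On each of them $\cO(D)$ has a section which is non-zero at $p$ and vanishes at the other node. These glue, extend by zero to $D$, and lift to $Y$ since $H^1(\cO_Y)=0$. So $p$ is not a base point of $|-K_X|$. This contradicts Bertini's theorem, as $D_X$ is general and singular at $p$. Thus the word of $(Y,D)$ is admissible.

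Call a pair $(X,D_X)$ \emph{standard} if its minimal resolution is a Looijenga pair with admissible word whose chains $\Gamma_i$ form the exceptional locus. In a small deformation of a standard pair the singularities of $X$ are unchanged, so the minimal resolutions form a family. The curve $D$ gains no nodes. It loses none, because each node lies on an exceptional curve. So standard pairs form an open substack, on which the isomorphism class of $w$ and of the element of $\cL(w)$ is locally constant. Within one family this substack is irreducible. By Proposition~\ref{pro:looijenga} the family determines $(w,T)$.

Conversely, the class of a given $(w,T)$ contains a pair with no $(-2)$-curve disjoint from $D$ \cite[Proposition~4.1]{GHK2}. By the Hodge index theorem and adjunction, no curve at all is then disjoint from $D$. Since $H$ has support $D$ and $H\cdot C_i>0$, contracting the chains gives a del Pezzo surface, and a standard pair. Finally, the chains can be contracted simultaneously over the irreducible base of Proposition~\ref{pro:looijenga}. The resulting deformation is equisingular, and so is locally trivial. Ampleness is open, so all standard pairs with invariants $(w,T)$ lie in one family.
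\end{proof}

\begin{eg}\label{eg:CP}
Consider a single $\frac1k(1,1)$ point with $k\geq5$. The admissible words are $(-k,c)$ with $c\geq0$, and $c=0$ gives one family. For $c\geq1$, corner moves turn the word into $(0,0,-d_1,\dots,-d_c)$ with $d=(2,\dots,2,k+2)$. So $c=1,2$ give one family each. For $c\geq3$, the triangulation with all diagonals at the last vertex is allowed exactly when $c\leq k+4$. The only other allowed triangulation is the second one of the square. This gives the $k+6$ families of \cite{CP}, the extra triangulation being their surface $B^{(k)}_k$.
\end{eg}

\section{Platonic Families}

\subsection{The construction}

\begin{dfn}\label{dfn:platonic}
A \emph{Platonic datum} consists of an interval $[-a,b]$, three functions $f_1,f_2,f_3$ on it of the form \eqref{eq:f}, and an integer $n\geq0$. Adding $n$ fibres with function $\min\{1,1-u\}$ gives
\[
g(u)=f_1(u)+f_2(u)+f_3(u)-1-n\max\{u,0\}.
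\]
We require the following.
\begin{enumerate}[label=(P\arabic*)]
\item $0<a<1$, $b>0$, and $f_i(0)<1$ for each $i$. The function $g$ is positive on $(-a,b)$ and vanishes at $-a$. Either $g(b)=0$ or $b=1$.
\item The singularity at the source, and those at breaks of the $f_i$ with $u\leq0$, are rigid.
\item Either $\sum_i\lfloor f_i(k)\rfloor>nk$ for some integer $k\in[1,b]$, or $\int_{-a}^bu\,g(u)\,du>0$.
\end{enumerate}
Isomorphisms permute the $f_i$ and add $m_iu$ to $f_i$, where $m_i\in\ZZ$ and $\sum m_i=0$.
\end{dfn}

Condition (P2) is local. For a cyclic point it says that the width is less than the height. For a non-cyclic source it is read from the equation of the index one cover. By \eqref{eq:sections}, the first alternative in (P3) says that $h^0(-K)>0$.

By \S\ref{sec:cstar} a datum defines del Pezzo surfaces with a $\CC^*$-action, which depend only on the positions of the fibres. They lie in one family, which we call \emph{the family of the datum}.

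\begin{eg}
Let $f=\min\{1+u,\frac{1-u}2\}$. Take $f_1=f+2u$, $f_2=f_3=f$ and $n=0$ on $[-\frac25,1]$. The general member of the family has basket $\{3\times\frac13(1,1),\frac15(1,1)\}$, degree $\frac95$ and $h^0(-K)=2$. By Theorem~\ref{thm:toric} it has no toric degeneration.

For $d\geq2$ let $f=\min\{1+du,\frac{1-u}2,1-2u\}$. Take $f_1=f+(d+1)u$, $f_2=f_3=f$ and $n=d-2$ on $[-\frac2{4d+1},\frac23]$. This gives infinitely many families with $h^0(-K)=0$ and degree greater than $\frac56$.
\end{eg}

\begin{lem}\label{lem:attract}
The general member $X$ of the family of a Platonic datum has a special divisor $E$ such that $X_E$ is described by that datum. The family has no complement.
\end{lem}
\begin{proof}
Let $X_0$ be a surface described by the datum. We first show that $T^1_{X_0}$ has no negative weights. For the local terms of \eqref{eq:T1} this follows from (P2) and Lemma~\ref{lem:weights}.

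Regard $X_0$ as an orbifold. Let $Z$ be its fixed curve, if any, and let $P$ be the set of isolated fixed points. The vector field of the action gives an exact sequence
\[
0\to\cO(Z)\to T\to\mathcal{I}_{Z\cup P}(-K)\to0 .
\]
Here $H^1(\cO(Z))=H^1(\cO_Z(Z))$, and $H^1(\mathcal{I}_{Z\cup P}(-K))$ is a quotient of $H^0(-K|_{Z\cup P})$. So each weight of $H^1(T)$ is the level of a fixed point. Weights are integers and levels are at least $-a>-1$, so no weight is negative.

By \cite[Theorem~1.1]{AHR}, $X_0$ has an equivariant miniversal deformation over a smooth connected affine $\CC^*$-variety $B$. As the tangent space has no negative weights, every orbit in $B$ has a limit in the fixed locus $B^0$. By (S2), the general member $X$ has a special divisor $E$ such that $X_E$ is a general fibre over $B^0$.

The functions $f_y$ are constant on a dense open subset of $B^0$, so it suffices to show that they are constant near $X_0$. By (P2) and Lemma~\ref{lem:weights} no local deformation has weight zero. The deformation over $B^0$ is therefore equivariantly trivial near each fixed point. It lifts to the minimal equivariant resolution on which the map to $\PP^1$ is a morphism. The fibres of this map are chains joining two fixed sections, and each component of a singular fibre persists:
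\begin{itemize}
\item exceptional curves persist by construction;
\item a curve with $l>1$ persists, as it is fixed by the subgroup of order $l$;
\item a non-exceptional curve with $l=1$ gives the first or last piece of $f_y$, by concavity, so it joins an isolated fixed point to one of the sections, which is an open condition.
\end{itemize}
This configuration, with its self-intersection numbers, determines the datum \cite{OW}.

Finally, $H^0(X_E,-K)$ has no negative weights because $a<1$, and no weight zero because there are three multiple fibres. By (S2),
\begin{equation}\label{eq:nonlc}
\ord_ED>A(E)\quad\text{for every }D\in|-K_X|.
\end{equation}
So the family has no complement.
\end{proof}

\subsection{Uniqueness of the special divisor}

In this subsection $X$ is a del Pezzo surface with no complement. For a special divisor $E$, let $W\to X$ extract $E$; if $E$ is a curve on $X$, put $W=X$. If $\Theta\geq0$ is a $\QQ$-divisor on $X$ with $\ord_E\Theta=A(E)$, write the pull-back of $K_X+\Theta$ as $K_W+E+\Theta_W$.

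\begin{lem}\label{lem:three}
Let $E$ be special. Then $E\cong\PP^1$, and there are three points $y_1,y_2,y_3\in E$ with the following property. For every effective $\Theta\sim_\QQ-K_X$ with $\ord_E\Theta=A(E)$, the different $\Diff_E(\Theta_W)$ has coefficient at least $\frac12$ at each $y_i$.
\end{lem}
\begin{proof}
Take a tiger whose only lc place is $E$, and add a general ample $\QQ$-divisor. This gives a plt pair $(W,E+\Lambda)$ with $K_W+E+\Lambda\sim_\QQ0$ and $\Lambda$ big. The curve $E$ is smooth. It is rational, either because it is exceptional or by adjunction for the tiger.

Run the $\Lambda$-MMP $W\to Z$. It contracts only components of $\Lambda$, so $(Z,E_Z)$ is plt and $-(K_Z+E_Z)$ is nef and big. The coefficients of $\Diff_{E_Z}(0)$ have the form $1-1/m$.

Suppose this different is supported at two points or fewer. Then it has a $1$-complement. For a plt pair with $-(K_Z+E_Z)$ nef and big, complements extend from $E_Z$ to $Z$ \cite[Proposition~4.4.1]{Pr}. We get an lc pair $(Z,D_Z)$ with $E_Z\leq D_Z\in|-K_Z|$. Each step of the MMP was positive for $K+E$, so the crepant pull-back of $D_Z$ to $W$ is effective. Its image on $X$ is a complement, a contradiction.

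So we may take the $y_i$ in the support of $\Diff_{E_Z}(0)$. The map $W\to Z$ is crepant for $K_W+E+\Theta_W$, and therefore $\Diff_E(\Theta_W)\geq\Diff_{E_Z}(0)$.
\end{proof}

\begin{lem}\label{lem:one}
Every tiger on $X$ has exactly one special lc place.
\end{lem}
\begin{proof}
One exists by (S1). Suppose that $\Delta\sim_\QQ-\lambda K_X$ has two, $E$ and $E'$. The non-klt locus of $(W,E+\Delta_W)$ is connected, by the Koll\'ar--Shokurov theorem. So this pair is not plt along $E$, and $\Diff_E(\Delta_W)$ has coefficient $1$ at some point $p$.

For $N\gg0$ the class $NH-A(E)E$ is ample on $W$. Hence there is an effective $G\sim_\QQ-NK_X$ with $\ord_EG=A(E)$ such that $G_W$ misses the $y_i$. For small $\epsilon>0$, add a general ample $\QQ$-divisor to $(1-\epsilon)\Delta+\epsilon G$ to make it equivalent to $-K_X$. By Lemma~\ref{lem:three}, $\Diff_E((1-\epsilon)\Delta_W)$ has coefficient at least $\frac12$ at each $y_i$.

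Two of these points, say $y_1$ and $y_2$, differ from $p$. But $\deg\Diff_E(\Delta_W)=2-(1-\lambda)H\cdot E\leq2$. It follows that
\begin{equation}\label{eq:end}
H\cdot E=0,\qquad\Diff_E(\Delta_W)=p+\tfrac12y_1+\tfrac12y_2,
\end{equation}
and that $\Delta_W$ misses $E\setminus\{p\}$. The same holds for $E'$.

Take a dlt model $(V,R+\Delta_V)$ of $(X,\Delta)$ which extracts only lc places, and whose reduced boundary $R$ contains $E$ and $E'$. Then $R$ is connected. By adjunction each component of $R$ meets at most two others. If it meets two, it is orthogonal to $H$ and disjoint from $\Delta_V$. By \eqref{eq:end}, each of $E$ and $E'$ meets just one other component, and is also orthogonal to $H$ and disjoint from $\Delta_V$.

So $R$ is a chain with ends $E$ and $E'$, it is the whole fibre over a point $x\in X$, and it is disjoint from $\Delta_V$. Thus $\Delta$ misses $x$. This gives $A(E)=0$, which is absurd.
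\end{proof}

\begin{pro}\label{pro:unique}
Let $X$ have no complement and let $\Theta\sim_\QQ-K_X$ be effective. At most one special divisor $E$ satisfies $\ord_E\Theta>A(E)$.
\end{pro}
\begin{proof}
Let $E$ be such a divisor, and let it be the lc place of a tiger $\lambda\Theta_0$ with $\Theta_0\sim_\QQ-K_X$. Put $\Theta_t=(1-t)\Theta_0+t\Theta$, with lc threshold $c(t)$. For $t\in[0,1]$ we have $\ord_E\Theta_t>A(E)$, so $c(t)<1$. Hence $c(t)\Theta_t$ is a tiger for rational $t$.

Computing on a fixed log resolution, $1/c(t)$ is the maximum of finitely many rational affine functions. So $[0,1]$ divides at rational points into intervals on whose interiors the set of lc places is constant. This set can only grow at the end points. By Lemma~\ref{lem:one} the special lc place is the same for all rational $t$. Thus $E$ is the special lc place of $c(1)\Theta$, which depends only on $\Theta$.
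\end{proof}

\subsection{Existence of the datum}

\begin{pro}\label{pro:exists}
Suppose that a family has no complement, and that its general member has $h^0(-K)>0$ or is not K-semistable. Then it is the family of a Platonic datum.
\end{pro}
\begin{proof}
Let $X$ be general. If there is $D\in|-K_X|$, its lc threshold $c$ is less than $1$, and we let $E$ be a special lc place of $cD$. Otherwise take $E$ from (S3). Put $X_0=X_E$. Then
\begin{equation}\label{eq:either}
\text{$-K_{X_0}$ has a section of positive weight,\quad or\quad}\textstyle\int u\,g(u)\,du>0 .
\end{equation}
By Lemma~\ref{lem:two}, every $\CC^*$-surface in the family has three multiple fibres. Let $l_1,l_2,l_3$ be their multiplicities on $X_0$, and put $\kappa=g(0)=\sum1/l_i-1$.

\emph{Step 1: singular points of negative level are rigid.} Near such a point $x$, the degeneration is induced by an equivariant map from $\mathbb{A}^1$ to the deformation space of $x$. The first space has positive weight, and the second has only negative weights by Lemma~\ref{lem:weights}. So the map is constant. The singularity therefore occurs on $X$, and is rigid. In particular $X_0$ has no Gorenstein singular point of negative level.

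\emph{Step 2: $a<1$.} Suppose $a\geq1$. For each $y$ choose a type $(l_y,q_y)$ attaining $f_y(0)$. Then $g(u)\leq\kappa+\sigma u$, where
\[
\sigma=\sum_yq_y/l_y=s+\sum_{i=1}^3r_i/l_i,\qquad s\in\ZZ,\quad1\leq r_i\leq l_i-1 .
\]
Thus $s+1+\kappa\leq\sigma\leq s+2-\kappa$. Since $g(-1)\geq0$ we have $\sigma\leq\kappa$. So either $s=-1$ and $\sigma=\kappa$, or $s\leq-2$ and $\sigma\leq-\kappa$.

In the first case all $r_i=1$, $g(-1)=0$, and every $f_y$ is linear on $[-1,0]$. The values $f_y(-1)$ are then integers. So the source is a Gorenstein point on three multiple curves, contradicting Step~1.

In the second case $g(u)\leq\kappa(1-u)$ for $u\geq0$, so $b\leq1$. Concavity gives $g(-u)\geq\kappa(1-u)$ for $u\in[0,1]$, and hence $\int u\,g\leq0$. By \eqref{eq:either} there is a section of positive weight. This forces $b=1$, $s=-2$ and $r_i=l_i-1$, and every $f_y$ is linear on $[0,1]$.

Subtract an integer multiple of $u$ from each $f_y$, to obtain $\bar f_y$ equal on $[0,1]$ to $(1-u)/l_i$ for the multiple fibres and to $1$ for the others. Adjust the types accordingly. Then
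\[
g(u)=2+u+\sum_y\big(\bar f_y(u)-1\big),\qquad\bar f_y(-1)\leq1 .
\]
Any further linear piece has larger slope. So it has $q\geq0$ over a multiple fibre, and $q\geq1$ elsewhere.

Suppose $q\geq1$ occurs over $y$. Then $\bar f_y(-1)\leq0$. Now $g(-1)\geq0$ forces $g(-1)=\bar f_y(-1)=0$ and $\bar f_{y'}(-1)=1$ for all $y'\neq y$. The source is then a Gorenstein point on two curves of multiplicity $2$, again contradicting Step~1.

So all further pieces have type $(1,0)$, lie over multiple fibres, and occur for $u\leq1-l_i$. If there are none, then $g=\kappa(1-u)$, so $a=1$ and the source is a curve. A fibre with $l_i=2$ meets it in an $A_1$ point, contradicting Step~1.

If there is one, then $a>1$ and the source is an isolated cyclic quotient point. The section of weight one vanishes to order $1+q$ along each curve of a multiple fibre, and along no other curve. Its divisor is therefore reduced, and it misses the sink. By Lemma~\ref{lem:reduced} the family has a complement. This contradiction proves that $a<1$.

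\emph{Step 3.} Replace $X_0$ by a general equivariant deformation. This preserves $[-a,b]$, condition \eqref{eq:either} and the singularities of negative level. By \eqref{eq:T1} and Lemma~\ref{lem:weights}, the singularities of level zero are now rigid. A reducible fibre which is not multiple consists of curves of types $(1,q)$ and $(1,q')$, meeting at a Gorenstein point of level zero. This point must be smooth, so $|q-q'|=1$, and we can normalise $f_y=\min\{1,1-u\}$. Thus $X_0$ is described by a Platonic datum.
\end{proof}

\section{The Proof of Theorem~\ref{thm:main}}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Proposition~\ref{pro:nodal}, the families with a complement are exactly those in (i) and (ii), without repetition. By Proposition~\ref{pro:exists}, every other family under consideration comes from a Platonic datum. Conversely, by Lemma~\ref{lem:attract}, (P3) and (S3), the family of a Platonic datum has no complement, and its general member has $h^0(-K)>0$ or is not K-semistable.

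Suppose that two data give the same family. Its general member $X$ has corresponding special divisors $E$ and $E'$, by Lemma~\ref{lem:attract}. We claim that there is an effective $\Theta\sim_\QQ-K_X$ with
\[
\ord_E\Theta>A(E)\quad\text{and}\quad\ord_{E'}\Theta>A(E').
\]
If $h^0(-K_X)>0$, any anti-canonical divisor will do, by \eqref{eq:nonlc}. Otherwise $S(E)>A(E)$ and $S(E')>A(E')$, by (P3). As in \cite{AZ}, choose a basis of $H^0(-mK_X)$ compatible with both filtrations. The averaged divisor of (S3) then works for large divisible $m$.

By Proposition~\ref{pro:unique} we have $E=E'$. Both data describe $X_E$, so they are isomorphic.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:degree}]
Let $X$ be the general member of a family not in the list. It is singular and K-semistable, with $h^0(-K_X)=0$. By Liu's inequality \cite{Liu}, each singularity $\CC^2/G$ of $X$ satisfies $K_X^2\leq9/|G|$. If $K_X^2\geq\varepsilon$ this bounds the Gorenstein index, and del Pezzo surfaces of bounded index form a bounded family \cite{Al}.

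If $K_X^2>9/5$ then $|G|\leq4$, and the only such rigid singularity is $\frac13(1,1)$. But del Pezzo surfaces with $\frac13(1,1)$ points and $h^0(-K)=0$ have degree at most $1$ \cite{CH}.
\end{proof}

\section{Mirror Symmetry}

\subsection{From words to Fano polygons}\label{sec:polygons}

The following construction is a combinatorial form of Symington's nodal trade \cite{Sy}. Let $(Y,D)$ have admissible type $w$, and let $p_i\in\tV$ be the lattice points of the curves $C_i$. The cone $\langle p_{i-1},p_i\rangle$ is that of $\Gamma_i$.

Define $m_i$ by $\det(m_i,p_{i-1})=\det(m_i,p_i)=1$, lifted to lie less than $\pi$ clockwise from this cone. On the cone, $\det(m_i,\cdot)$ is the log discrepancy. Evaluating on a neighbour of $p_i$ in the fan gives $m_{i+1}-m_i=\delta_ip_i$. So the $m_i$ are the vertices of a $\mu$-invariant, locally convex \emph{spiral}. Its edges have lattice lengths $\delta_i$ and lie at lattice distance one from the origin. The spiral is determined by these lengths and by the oriented chains $\Gamma_i$.

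After corner blow-ups, $(Y,D)$ has a \emph{toric model}: it is obtained from a toric pair by $n_j\geq0$ interior blow-ups on the $j$th boundary component \cite[Proposition~1.3]{GHK1}. Sending each $v_j$ to the corresponding ray generator of the toric fan defines a piecewise linear homeomorphism
\[
\Phi\colon\tV/\mu\to\RR^2\setminus\{0\}.
\]
On crossing the ray of $v_j$, it changes by the shear $x\mapsto x-n_j\det(v_j,x)v_j$.

Where the spiral crosses this ray, its incoming and outgoing directions are $p$ and $p-\omega v_j$ for some $\omega\geq0$. The shear increases $\omega$ by $n_jh$, where $h=\det(v_j,p)$. So the image of the spiral bounds a convex polygon $Q$ with all edges at lattice distance one from the origin. That is, $Q$ is dual to a Fano polygon $P$.

By \eqref{eq:local}, a general deformation of the toric pair $(X_P,\partial X_P)$ has the singularities $\Gamma_i$, in the same order and with the same orientations. Degrees add when a node is smoothed, so its boundary components have degrees $\delta_i$. Hence \emph{the family of $X_P$ has word $w$}.

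\subsection{Mutation classes of polygons}

\begin{proof}[Proof of Theorem~\ref{thm:toric}]
A toric surface has a complement, so its family has type (i) or (ii). For type (i) the theorem is \cite[Theorem~1.2]{KNP}. Consider a family of type (ii) with word $w$. If $\theta^+\leq\pi$, it is the only family with this word, so it contains the surface $X_P$ of \S\ref{sec:polygons}.

Suppose $\theta^+>\pi$, and let $(X,D_X)$ be a standard pair. Choose a corner blow-up $(Y,D)$ of its minimal resolution which dominates a pair as in Lemma~\ref{lem:ruled}. Let $E$ be the strict transform of $B_1$. The chain $D-E$ is connected and supports the pull-back of $F+S$, which has square $2$. By the Perron--Frobenius theorem it is the support of an effective divisor $G$ which is positive on each of its components. Also $G\cdot E>0$.

So $G$ is nef and big, and the curves orthogonal to it contain no node of $D$. Hence for small $\eta>0$ we can write $G\sim_\QQ\eta H+G'$, where $G'\geq0$ contains no component or node of $D$. For small $\epsilon>0$ the pair $(Y,D-\epsilon G+\epsilon G')$ is lc with $E$ as its only lc place, and its log canonical class is $-\epsilon\eta H$. Its boundary pushes forward to a tiger, so $E$ is special.

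Since $\ord_ED_X=A(E)$, the surface $X_E$ has an anti-canonical section of weight zero. It therefore has at most two multiple fibres, and the family contains a toric surface by Lemma~\ref{lem:two}.

Mutation-equivalent polygons give the same family \cite{Il,A+}. So for each admissible $w$, the mutation classes with word $w$ map onto the finite set $\cL(w)/\Aut(w)$ of families with word $w$. To prove that this map is bijective, it suffices to show that there are at most $|\cL(w)/\Aut(w)|$ such mutation classes.

Let $P$ be a Fano polygon whose family has word $w$, and let $Q$ be its dual. Take a smooth toric surface whose fan contains the rays through the vertices of $Q$. On the divisor of a vertex of width $\omega$ and height $h$, make $\lfloor\omega/h\rfloor$ interior blow-ups. This reverses the construction of \S\ref{sec:polygons}, and turns $\partial Q$ into the spiral of $w$. So the resulting pair defines an element of $\cL(w)/\Aut(w)$.

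Suppose that $P$ and $P'$ define the same element. Deformations of a pair with a toric model are obtained by moving the centres of the blow-ups \cite{GHK2}. So a general pair in this class has two toric models, which send the spiral to $\partial Q$ and $\partial Q'$ respectively.

Any two toric models are related by corner blow-ups and elementary transformations \cite[Proposition~3.27]{HK}. Corner blow-ups do not change $\Phi$. An elementary transformation exchanges an interior blow-up on the divisor of a ray $\rho$ for one on the divisor of $-\rho$. It changes $\Phi$ by a unit shear on one side of the line $\RR\rho$, which is the action of a mutation on the dual polygon \cite{KNP}. Thus $P$ and $P'$ are mutation equivalent, and the bound follows.
\end{proof}

\end{document}
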